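\documentclass[leqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\rn}{\mathbb R^n}
\newcommand{\Sp}{\mathbb S}
\newcommand{\HN}{\mathcal H^{n-1}}
\newcommand{\loc}{{\rm loc}}
\newcommand{\ep}{\varepsilon}

\title{The sharp distortion condition in Reshetnyak's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Mappings of finite distortion in $W^{1,n}$, or in slightly larger Orlicz-Sobolev spaces, have weakly monotone components and are therefore continuous. We find, for $n\ge3$, the threshold on the distortion $K$ beyond which they may cease to be discrete and open. A nonconstant mapping is discrete and open if, locally, $|\{K>t\}|=o\big((t\log t\log\log t)^{1-n}\big)$. A Lipschitz mapping shows that $o$ cannot be replaced by $O$. For Orlicz spaces we obtain an integral test, which is necessary for all Young functions and sufficient for those of regular growth. In particular, $K\in L^{n-1}\log^\alpha L$ suffices if and only if $\alpha>n-2$. Membership in the Lorentz space $L^{n-1,q}$ suffices if and only if $q\le\frac1{n-1}$.
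\end{abstract}

\section{Introduction}\label{intro}

Let $\Omega$ be a domain in $\rn$. A mapping $f\in W^{1,1}_\loc(\Omega,\rn)$ has finite distortion if its Jacobian $J_f$ is locally integrable and
\[
|Df|^n\le KJ_f\qquad\hbox{a.e. in $\Omega$}
\]
for some measurable $K:\Omega\to[1,\infty)$. Here $|Df|$ is the operator norm. The least such $K$ is denoted by $K_f$. By Reshetnyak's theorem \cite{Re}, a nonconstant mapping with bounded distortion is continuous, open, and discrete, the last term meaning that preimages of points are discrete sets. Nonlinear elasticity only supplies integral bounds for $K_f$, and one wants to know which of them preserve these conclusions.

Continuity is well understood. It holds if $f\in W^{1,n}_\loc$ \cite{GV}, and Manfredi \cite{Man} traced this back to the weak monotonicity of the components of $f$. By \cite{IKO,KKMOZ}, it persists in the Orlicz-Sobolev space $W^{1,P}_\loc$ when
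\begin{equation}\label{P}
\int^\infty\frac{P(t)}{t^{n+1}}\,dt=\infty,\qquad \frac{P(t)}{t^p}\ \hbox{ increases near infinity for some $p>n-1$,}
\end{equation}
and the divergence of the integral is indispensable. Carozza and Cianchi \cite{CC} obtained a continuity criterion for weakly monotone functions which is free of the second requirement in \eqref{P}. They also showed that, for $n\ge3$, weakly monotone functions in $W^{1,A}_\loc$ are locally bounded and continuous outside a small set under the Calder\'on type condition
\begin{equation}\label{calderon}
\int^\infty\Big(\frac t{A(t)}\Big)^{\frac1{n-2}}dt<\infty .
\end{equation}

The sharp condition for discreteness and openness has been missing. An example of Ball \cite{Ba} shows that $K_f\in L^p$ is not enough if $p<n-1$. Iwaniec and \v Sver\'ak \cite{IS} proved that $K_f\in L^1$ suffices for planar mappings in $W^{1,2}$, and conjectured that $K_f\in L^{n-1}$ suffices in $W^{1,n}$. After the work of Heinonen and Koskela \cite{HeK}, the case $p>n-1$ was settled by Manfredi and Villamor \cite{MV}. Bj\"orn \cite{Bj} extended their result to certain Orlicz spaces; on the scale $L^{n-1}\log^\alpha L$, this approach reaches $\alpha>n(n-2)$. The exponent $n-1$ is admissible under additional assumptions on the fibres, the multiplicity or the inner distortion \cite{HM,HK,Ra}; see \cite{DS} for a recent use in elasticity. In general it is not, since Hencl and Rajala \cite{HR1,HR2} constructed a non-discrete mapping with $K_f\in L^{n-1}$. The threshold thus lies strictly between $L^{n-1}$ and the spaces $L^p$ with $p>n-1$.

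In this paper we locate it for every $n\ge3$. Theorem \ref{weak} states that a nonconstant mapping of finite distortion in $W^{1,n}_\loc$ is discrete and open if, locally,
\begin{equation}\label{small}
|\{K_f>t\}|=o\big((t\log t\log\log t)^{1-n}\big)\qquad\hbox{as $t\to\infty$,}
\end{equation}
and that this is false with $O$ in place of $o$. The corresponding condition for $K_f\in L^A_\loc$ is
\begin{equation}\label{ours}
\int^\infty\frac{A(t)}{t^n(\log t\log\log t)^{n-1}}\,dt=\infty .
\end{equation}
By Theorem \ref{orlicz}, it is necessary for every Young function $A$, and sufficient when $A$ grows regularly. The positive results also hold in $W^{1,P}_\loc$ under \eqref{P}. They come from a single criterion, Theorem \ref{criterion}.

The proofs here, like those of \cite{Man,CC}, rest on inequalities on $(n-1)$-dimensional spheres, so one might have expected \eqref{calderon} to be the answer. That condition is sufficient if $A(t)/t^{n-1}$ increases (Corollary \ref{cor}). It is not necessary, and without the monotonicity it is not sufficient either (Section \ref{examples}). The latter fact follows from Theorem \ref{lorentz}, which solves the problem in Lorentz spaces.

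Our starting point is the estimate of \cite{MV} for the gradient of $\log\log(1/|f|)$, derived as in \cite{OZ}. We show that the energy in this estimate decays, from one sublevel set of $|f|$ to a smaller one, as fast as it would for a mapping of bounded multiplicity, up to an error governed by the tail of $K_f^{n-1}$. This is iterated along a chain of thin shells whose position is chosen by averaging. Controlling the growth of the multiplicity is a theme of \cite{Ra}, and cut-off functions adapted to selected spheres are used, for instance, in \cite{BS}. The counterexamples collapse a segment and wrap the cylinders around it many times over spheres, an idea due to Hencl and Rajala. The new feature is that the frequency of the wrapping in the angular directions varies from point to point.

\section{Function spaces and mappings of finite distortion}\label{back}

Throughout, $n\ge3$. By a Young function we mean a convex function $A:[0,\infty)\to[0,\infty)$, not identically zero, with $A(0)=0$. A measurable function $g$ belongs to the Orlicz space $L^A(E)$ if $A(\lambda|g|)\in L^1(E)$ for some $\lambda>0$. The space $W^{1,A}$ consists of the functions that lie in $L^A$ together with their weak derivatives. For $0<p,q<\infty$, the Lorentz space $L^{p,q}(E)$ is defined by the condition
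\[
\int_0^\infty t^{q-1}|\{|g|>t\}|^{q/p}\,dt<\infty .
\]
These spaces increase with $q$. Local spaces are defined as usual. We write $B_\rho$ and $S_\rho$ for the ball and the sphere of radius $\rho$ centered at $0$, and $\Sp^d$ for the unit sphere of $\R^{d+1}$.

We need three classical inequalities on spheres. Fix $0<r_0<r_1$, $c_0>0$ and $p>n-1$. Let $\rho\in[r_0,r_1]$, and let $v\in W^{1,p}(S_\rho)$ be continuous. The constants below depend only on $n,p,r_0,r_1,c_0$. Morrey's inequality reads
\begin{equation}\label{morrey}
|v(x)-v(y)|\le C|x-y|^{1-\frac{n-1}p}\|\nabla v\|_{L^p(S_\rho)},
\end{equation}
and its endpoint version \cite{St} is
\begin{equation}\label{stein}
{\rm osc}_{S_\rho}v\le C\int_0^\infty\HN(\{|\nabla v|>t\})^{\frac1{n-1}}\,dt .
\end{equation}
Suppose next that $v=0$ on a set of measure at least $c_0$, and that $v\ge\ell>0$ on a set of measure at least $e^{-\lambda}$, where $\lambda\ge1$. Then Trudinger's exponential inequality \cite{Tr} gives
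\begin{equation}\label{trud}
\ell\le C\lambda^{\frac{n-2}{n-1}}\|\nabla v\|_{L^{n-1}(S_\rho)} .
\end{equation}

We call a mapping of finite distortion \emph{admissible} if it is continuous, belongs to $W^{1,p}_\loc(\Omega,\rn)$ for some $p>n-1$, and satisfies
\begin{equation}\label{div}
\int_\Omega\zeta\,({\rm div}\,V)(f)\,J_f\,dx=-\int_\Omega\big\langle({\rm adj}\,Df)\,V(f),\nabla\zeta\big\rangle\,dx
\end{equation}
for all $V\in C^1(\rn,\rn)$ and $\zeta\in C_0^\infty(\Omega)$. By mollification, \eqref{div} then holds for compactly supported Lipschitz functions $\zeta$.

Mappings of finite distortion in $W^{1,n}_\loc$ are admissible, by \cite{GV} and smooth approximation. So are those in $W^{1,P}_\loc$, if $P$ satisfies \eqref{P}. Indeed, they are continuous, and a nonnegative Jacobian of a mapping in $W^{1,P}_\loc$ is locally integrable and equals the distributional Jacobian; see \cite{KKMOZ}. Apply the latter fact, near the support of $\zeta$, to $f$ and to the mapping obtained by replacing $f_i$ with $V_i(f)+Cf_i$, where $C$ is large. Subtracting and summing over $i$ gives \eqref{div}.

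A continuous mapping is \emph{light} if its fibres are totally disconnected. It is \emph{sense-preserving} if $\deg(f,G,y)>0$ for every domain $G\subset\subset\Omega$ and every $y\in f(G)\setminus f(\partial G)$. By a theorem of Titus and Young \cite{TY}, a light, sense-preserving mapping is discrete and open.

\section{Main results}\label{main}

Let $K_f\in L^{n-1}_\loc(\Omega)$. For a ball $B\subset\subset\Omega$, we measure the tail of $K_f^{n-1}$ on a doubly logarithmic scale by
\[
\Theta_B(s)=\bigg(e^{(n-2)s}\int_{B\cap\{K_f>\exp(e^s)\}}K_f^{n-1}\,dx\bigg)^{\frac1{n-1}}\qquad\hbox{for $s\ge0$.}
\]

\begin{theorem}\label{criterion}
Let $f$ be a nonconstant admissible mapping with $K_f\in L^{n-1}_\loc(\Omega)$. Assume that
\begin{equation}\label{crit}
\liminf_{m\to\infty}\frac1{\sqrt m}\int_0^m\sqrt{\Theta_B(s)}\,ds=0
\end{equation}
for every ball $B\subset\subset\Omega$. Then $f$ is discrete and open.
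\end{theorem}

The borderline behaviour in \eqref{crit} is $\Theta_B(s)=1/s$. The next theorem shows that discreteness can really be lost there. We write $x=(x',z)\in\R^{n-1}\times\R$.

\begin{theorem}\label{weak}
{\rm(i)} A nonconstant admissible mapping that satisfies \eqref{small} in every ball $B\subset\subset\Omega$ is discrete and open.

{\rm(ii)} There exist a cylinder $U=\{|x'|<r_*\}\times(2,3)$ and a Lipschitz mapping $f:U\to\rn$, with $J_f>0$ a.e., such that $f=0$ on the axis of $U$ and
\begin{equation}\label{profile}
K_f(x)\le\frac C{r\log\frac1r\,\log\log\frac1r},\qquad r=|x'|.
\end{equation}
In particular, $|\{K_f>t\}|=O\big((t\log t\log\log t)^{1-n}\big)$, and $f$ is not discrete.
\end{theorem}

We say that a Young function $A$ is \emph{regular} if there is $\ep>0$ such that, for large $t$,
\begin{equation}\label{regular}
\frac{A(t)}{t^{n-1}\log^\ep t}\ \hbox{ is non-decreasing and }\ \frac{A(t)}{t^{n-1}(\log t)^{n-2}(\log\log t)^{n-1}}\ \hbox{ is monotone.}
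\end{equation}

\begin{theorem}\label{orlicz}
Let $A$ be a Young function.

{\rm(i)} If $A$ is regular and satisfies \eqref{ours}, then every nonconstant admissible mapping with $K_f\in L^A_\loc(\Omega)$ is discrete and open.

{\rm(ii)} If \eqref{ours} fails, then some nonconstant Lipschitz mapping with $K_f\in L^A$ is not discrete.
\end{theorem}

Under condition \eqref{calderon}, less regularity is needed.

\begin{corollary}\label{cor}
Let $A$ be a Young function that satisfies \eqref{calderon}, and assume that $A(t)/t^{n-1}$ is non-decreasing for large $t$. Then every nonconstant admissible mapping with $K_f\in L^A_\loc(\Omega)$ is discrete and open.
\end{corollary}

In Lorentz spaces the answer is as follows. The positive half is obtained by the method of \cite{MV,Bj}; the point is that it cannot be improved.

\begin{theorem}\label{lorentz}
If $0<q\le\frac1{n-1}$, then every nonconstant admissible mapping with $K_f\in L^{n-1,q}_\loc(\Omega)$ is discrete and open. If $q>\frac1{n-1}$, then some nonconstant Lipschitz mapping with $K_f\in L^{n-1,q}$ is not discrete.
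\end{theorem}

\begin{remark}
The results are sharp for discreteness, and hence for the full conclusion of Reshetnyak's theorem. We make no claim of sharpness for openness alone.
\end{remark}

\section{Proofs of the main results}\label{proofs}

We first describe what happens when the conclusion fails. We write $K=K_f$ and
\[
u=\log\frac1{|f|},\qquad\hbox{with $u=\infty$ where $f=0$.}
\]

\begin{lemma}\label{reduction}
Let $f$ be a nonconstant admissible mapping which is not both discrete and open. After translations of the domain and the target, and multiplication of $f$ by a positive constant, there are $0<r_0<r_1$, $c_0>0$ and $t_1>1$ such that $B_{2r_1}\subset\subset\Omega$, $u>1$ in $B_{2r_1}$, and
\begin{equation}\label{setting}
S_\rho\cap\{f=0\}\ne\emptyset,\qquad\HN(S_\rho\cap\{u\le t_1\})\ge c_0\qquad\hbox{for all $\rho\in[r_0,r_1]$.}
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $f$ is light. Let $G\subset\subset\Omega$ be a domain and $y\in f(G)\setminus f(\partial G)$. Choose $\delta>0$ with $2\delta<{\rm dist}(y,f(\partial G))$. Let $\phi\ge0$ be smooth and supported within distance $\delta$ of $y$, with $\phi(y)>0$ and $\int\phi=1$, and write $\phi={\rm div}\,V$ with $V$ smooth. Let $\zeta\in C^\infty_0(G)$ equal $1$ on $G\cap\{|f-y|\le2\delta\}$. For mollifications $f_k$ of $f$ and large $k$,
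\[
\deg(f,G,y)=\int\zeta\,\phi(f_k)J_{f_k}\,dx=-\int\langle({\rm adj}\,Df_k)V(f_k),\nabla\zeta\rangle\,dx .
\]
We let $k\to\infty$ and use \eqref{div} to find that $\deg(f,G,y)=\int_G\phi(f)J_f\,dx$. If this integral vanished, then $J_f$, and hence $Df$, would vanish a.e. near a preimage of $y$, contrary to lightness. Thus $f$ is sense-preserving, and therefore discrete and open, which we excluded.

So $f$ is not light, and we may assume that $F=f^{-1}(0)$ contains a connected set with more than one point. We claim that there is an arbitrarily small sphere, near some fixed point of $\Omega$, which is not contained in $F$, and such that all concentric spheres of nearby radius meet $F$. If $F$ has empty interior, center the sphere at a point of that connected set. Otherwise, since $F\neq\Omega$, the interior of $F$ has a boundary point in $\Omega$. Close to it pick $a$ in the interior of $F$ and $b\notin F$, and take the sphere with diameter $[a,b]$. This proves the claim, and the lemma follows by the continuity of $f$.
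\end{proof}

Until the end of the proof of Theorem \ref{criterion}, $f$ is as in Lemma \ref{reduction}, and $K\in L^{n-1}(B_{2r_1})$. Set
\[
g=\frac{J_f^{1/n}}{|f|\,u}\quad\hbox{where $f\ne0$,}\qquad g=0\quad\hbox{where $f=0$.}
\]
Then $|\nabla\log u|\le K^{1/n}g$ a.e. in $\{f\ne0\}$. Inequality \eqref{MVest} below is the estimate of \cite{MV,OZ}, and \eqref{decay} is the decay property mentioned in Section \ref{intro}.

\begin{lemma}\label{cacc}
Let $\eta\ge0$ be a Lipschitz function with compact support in $B_{2r_1}$. Set
\[
E(t)=\int_{\{u>t\}}\eta^ng^n\,dx,\qquad I(t)=\int_{\{u>t\}}|\nabla\eta|^nK^{n-1}\,dx .
\]
Then
\begin{equation}\label{MVest}
E(1)\le\big(\tfrac n{n-1}\big)^nI(1),
\end{equation}
and, for $t\ge1$ and $R\ge2$,
\begin{equation}\label{decay}
E(Rt)\le2^nR^{1-n}E(t)+R^{(n-1)^2}I(t).
\end{equation}
\end{lemma}

\begin{proof}
Let $h\in C^1(\R)$ vanish near $+\infty$. The field $V(y)=h(\log\frac1{|y|})\,y/|y|^n$ has divergence $-h'(\log\frac1{|y|})/|y|^n$. Since $|{\rm adj}\,Df|\le(KJ_f)^{(n-1)/n}$, identity \eqref{div} with $\zeta=\eta^n$ yields
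\begin{equation}\label{test}
-\int\eta^nh'(u)\,u^ng^n\,dx\le n\int|h(u)|\,u^{n-1}(\eta g)^{n-1}|\nabla\eta|K^{\frac{n-1}n}\,dx ,
\end{equation}
the integrals being taken over $\{f\neq0\}$. Because $J_f=0$ a.e. on each level set of $u$, this extends by approximation to continuous, piecewise $C^1$ functions $h$. Only the values of $h$ on $[1,\infty)$ matter.

Take $h(s)=(s^{1-n}-M^{1-n})_+$. By H\"older's inequality, the finite quantity $E_M=\int_{\{u<M\}}\eta^ng^n\,dx$ satisfies $(n-1)E_M\le nE_M^{(n-1)/n}I(1)^{1/n}$. Letting $M\to\infty$ gives \eqref{MVest}.

Next, let $h_0$ be the continuous function that vanishes for $s\le t$, is affine on $[t,2t]$, equals $(Rt)^{1-n}$ on $[2t,Rt]$, and equals $s^{1-n}$ for $s\ge Rt$. Then $0\le h_0(s)\le s^{1-n}$, and $s^nh_0'(s)\le2^nR^{1-n}$ on $(t,2t)$. Use $h=(h_0-M^{1-n})_+$ in \eqref{test} and let $M\to\infty$. We obtain
\[
(n-1)E(Rt)\le2^nR^{1-n}E(t)+nE(t)^{\frac{n-1}n}I(t)^{\frac1n}.
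\]
By Young's inequality, the last term is at most $(n-1)R^{1-n}E(t)+R^{(n-1)^2}I(t)$. This proves \eqref{decay}.
\end{proof}

The next lemma converts energy into smallness of level sets on a sphere. Put
\[
Q=4^n,\qquad\tau_j=Q^j\quad\hbox{for $j\ge0$.}
\]
Define $b_0(\rho)=\int_{S_\rho}K^{n-1}d\HN$ and, for $i,j\ge1$,
\[
b_j(\rho)=\tau_j^{n-2}\bigg(e^{-\tau_j}+\int_{S_\rho\cap\{K>e^{\tau_j}\}}K^{n-1}d\HN\bigg),\qquad\beta_i(\rho)=\sum_{j=0}^i2^{j-i}b_j(\rho).
\]
Splitting $K$ at the level $e^{\tau_j}$ shows that, for $j\ge1$,
\begin{equation}\label{smallset}
\int_FK^{n-1}d\HN\le\tau_j^{2-n}b_j(\rho)\qquad\hbox{if $F\subset S_\rho$ and $\HN(F)\le e^{-n\tau_j}$.}
\end{equation}
Call $\rho\in[r_0,r_1]$ \emph{ordinary} if $b_0(\rho)<\infty$, the restriction of $f$ to $S_\rho$ belongs to $W^{1,p}(S_\rho)$ with tangential derivative given by $Df$, and the distortion inequality holds $\HN$-a.e. on $S_\rho$. Almost every $\rho$ is ordinary. Constants $C$ and $c$ may now depend on $f$ and on the data in Lemma \ref{reduction}, but not on the parameters $i,j,m,\rho,t$.

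\begin{lemma}\label{sphere}
Let $\rho$ be ordinary, $t\ge t_1$ and $i\ge1$. If
\[
\Delta\ge C\bigg(\tau_i^{n-2}\int_{S_\rho\cap\{u>t\}}g^n\,d\HN\bigg)^{\frac1n}\beta_i(\rho)^{\frac1{n(n-1)}}
\]
for a sufficiently large $C$, then $\HN(S_\rho\cap\{u>te^\Delta\})\le e^{-n\tau_i}$.
\end{lemma}

\begin{proof}
Let $v=\min\{(\log(u/t))_+,\Delta+1\}$ on $S_\rho$, and $\mathcal G=\|g\|_{L^n(S_\rho\cap\{u>t\})}$. As $v$ is a Lipschitz function of $|f|$, it belongs to $W^{1,p}(S_\rho)$. Moreover, $|\nabla v|\le K^{1/n}g\chi_{\{u>t\}}$, and $v$ vanishes on a set of measure at least $c_0$. Set $\ell_0=0$ and
\[
\ell_j=\inf\{\ell\ge0:\HN(\{v>\ell\})\le e^{-n\tau_j}\}\qquad\hbox{for $j\ge1$.}
\]
If $\ell_{j+1}>\ell_j$, then $\HN(\{v\ge\ell_{j+1}\})\ge e^{-n\tau_{j+1}}$. We apply \eqref{trud} to $(v-\ell_j)_+$, then H\"older's inequality, and then \eqref{smallset}, or the definition of $b_0$ if $j=0$. This gives
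\[
\ell_{j+1}-\ell_j\le C\tau_j^{\frac{n-2}{n-1}}\,\mathcal G\bigg(\int_{\{v>\ell_j\}}K^{n-1}d\HN\bigg)^{\frac1{n(n-1)}}\le C\tau_j^{\frac{n-2}n}\,\mathcal G\,b_j(\rho)^{\frac1{n(n-1)}} .
\]
For $j<i$ we have $\tau_j^{(n-2)/n}\le4^{j-i}\tau_i^{(n-2)/n}$ and $b_j\le2^{i-j}\beta_i$. Summing a geometric series shows that $\ell_i\le\Delta$, which is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
Suppose that the conclusion fails, and normalize $f$ as in Lemma \ref{reduction}. Set
\[
a_i=\bigg(\int_{r_0}^{r_1}\beta_i(\rho)\,d\rho\bigg)^{\frac1{2(n-1)}},\qquad\Sigma_m=\sum_{i=1}^ma_i .
\]
Since $\beta_i\ge2^{-i}b_0$, we have $a_i\ge c\,2^{-i}$. Write $\Theta=\Theta_{B_{r_1}}$. For $j\ge1$,
\[
\int_{r_0}^{r_1}b_j\,d\rho\le\Theta(j\log Q)^{n-1}+r_1\tau_j^{n-2}e^{-\tau_j},
\]
and $\Theta(j\log Q)\le Q\,\Theta(s)$ if $(j-1)\log Q\le s\le j\log Q$. By the subadditivity of powers less than one, $\Sigma_m\le C+C\int_0^{m\log Q}\sqrt\Theta\,ds$. Hence \eqref{crit} implies
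\begin{equation}\label{Sigma}
\liminf_{m\to\infty}\Sigma_m^2/m=0 .
\end{equation}
Fix an integer $m$ with $\Sigma_m^2\le m$.

\smallskip\noindent
\emph{Step 1: choice of the shells.} Let $\delta=(r_1-r_0)/2$ and $d_i=\delta a_i/\Sigma_m$ for $1\le i\le m$. Given $\rho_1\in[r_1-\delta,r_1]$, put $\rho_{i+1}=\rho_i-d_i$. All these radii lie in $[r_0,r_1]$. Define
\[
Z_i=\frac1{d_i}\bigg(\frac1{d_i}\int_{\rho_{i+1}}^{\rho_i}\beta_i\,d\rho\bigg)^{\frac1{n-1}} .
\]
By Fubini's theorem and Jensen's inequality, the mean value of $Z_i$ with respect to $\rho_1$ is at most $Ca_i^2/d_i\le Ca_i\Sigma_m$. We may therefore fix $\rho_1$ in such a way that
\begin{equation}\label{sumZ}
\sum_{i=1}^mZ_i\le C\Sigma_m^2 .
\end{equation}

\smallskip\noindent
\emph{Step 2: iteration.} Starting from $t_1$, we define increasing levels $t_i$. Once $t_i$ is known, let
\[
E_i=\int_{B_{\rho_i}\cap\{u>t_i\}}g^n\,dx,\qquad Y_i=(\tau_i^{n-2}E_i)^{\frac1{n-1}} .
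\]
By \eqref{MVest}, these numbers are finite, and $Y_1\le C$. Let $G_i$ be the set of ordinary $\rho\in(\rho_{i+1},\rho_i)$ such that
\begin{gather*}
\int_{S_\rho\cap\{u>t_i\}}g^n\,d\HN\le\frac{4E_i}{d_i},\qquad\beta_i(\rho)\le4(d_iZ_i)^{n-1},\\
\int_{S_\rho}|Df|^p\,d\HN\le\frac4{d_i}\int_{B_{r_1}}|Df|^p\,dx .
\end{gather*}
Chebyshev's inequality gives $|G_i|\ge d_i/4$. For $\rho\in G_i$ and $t=t_i$, the bound in Lemma \ref{sphere} is at most $CY_i^{(n-1)/n}Z_i^{1/n}$. So, if we set
\[
\Delta_i=C(Y_i+Z_i),\qquad t_i'=t_ie^{\Delta_i},\qquad t_{i+1}=\tfrac Q2\,t_i',
\]
then
\begin{equation}\label{level}
\HN(S_\rho\cap\{u>t_i'\})\le e^{-n\tau_i}\qquad\hbox{for $\rho\in G_i$.}
\end{equation}

Consider $\eta(x)=|G_i\cap(|x|,\infty)|/|G_i|$. This function equals $1$ in $B_{\rho_{i+1}}$, vanishes outside $B_{\rho_i}$, and satisfies $0\le\eta\le1$ and $|\nabla\eta(x)|\le4d_i^{-1}\chi_{G_i}(|x|)$ a.e. By \eqref{level} and \eqref{smallset},
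\[
I(t_i')\le4^nd_i^{-n}\tau_i^{2-n}\int_{G_i}b_i\,d\rho\le4^n\tau_i^{2-n}Z_i^{n-1}.
\]
Apply \eqref{decay} with $t=t_i'$ and $R=Q/2$, and multiply by $\tau_{i+1}^{n-2}$. Since $Q^{n-2}2^nR^{1-n}=\frac12$, we get
\[
Y_{i+1}^{n-1}\le\tfrac12Y_i^{n-1}+CZ_i^{n-1},\qquad\hbox{whence}\qquad Y_{i+1}\le2^{-\frac1{n-1}}Y_i+CZ_i .
\]
Summing over $i$ and using \eqref{sumZ} yields $\sum_{i=1}^m\Delta_i\le C(1+\Sigma_m^2)$. Therefore
\begin{equation}\label{upper}
t_m'\le C\,(Q/2)^m\,e^{C\Sigma_m^2}.
\end{equation}

\smallskip\noindent
\emph{Step 3: conclusion.} Take $\rho\in G_m$. By \eqref{setting}, $f$ vanishes at some $x_*\in S_\rho$. By \eqref{morrey},
\[
|f(x)|\le Cd_m^{-1/p}|x-x_*|^\kappa\quad\hbox{on $S_\rho$,}\qquad\kappa=1-\tfrac{n-1}p .
\]
Thus $S_\rho\cap\{u>t_m'\}$ contains a spherical cap of radius $c\,(d_m^{1/p}e^{-t_m'})^{1/\kappa}$. Compare this with \eqref{level}, and recall that $d_m\ge c\,2^{-m}/\sqrt m$. It follows that $Q^m=\tau_m\le C(m+t_m')$. Together with \eqref{upper}, this gives
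\[
1\le CmQ^{-m}+C\,2^{-m}e^{C\Sigma_m^2}
\]
for every $m$ with $\Sigma_m^2\le m$, in contradiction with \eqref{Sigma}.
\end{proof}

The counterexamples require a family of branched coverings of a sphere by a cylinder, along which frequency is transferred from the axial direction to the angular ones. The folding maps that we use are those behind Zorich's mapping \cite{Zo}. Much more general deformations of such coverings occur in \cite{Ri,DP}. For our purpose, conjugation by rotations is enough.

\begin{lemma}\label{family}
There exist $L=L(n)\ge1$ and a locally Lipschitz map
\[
\Phi:[0,\infty)\times\Sp^{n-2}\times\R\to\Sp^{n-1},\qquad(\nu,\theta,h)\mapsto\Phi_\nu(\theta,h),
\]
such that, almost everywhere,
\[
|\partial_\nu\Phi|\le L,\qquad|D_\theta\Phi|\le L2^\nu,\qquad|\partial_h\Phi|\le L2^{-(n-2)\nu},\qquad J_{\Phi_\nu}\ge1/L .
\]
\end{lemma}

\begin{proof}
For $k\ge1$, let $\pi_k:\Sp^k\to[0,1]^k$ be even in the last coordinate, map each of the two corresponding closed hemispheres onto the cube in a bi-Lipschitz way, and commute with permutations of the first $k$ coordinates. Stereographic projection of a hemisphere onto a ball, followed by radial stretching onto the cube, has these properties. The map $\pi_k$ preserves orientation on one hemisphere and reverses it on the other.

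Let $d=n-1$. Suppose that an oriented $d$-manifold is tiled by a locally finite family of closed cells, and that a continuous map $F$ sends each cell onto $[0,1]^d$ in a bi-Lipschitz way. Then $F$ has a unique continuous \emph{lift} $\widehat F$ into $\Sp^d$ such that $\pi_d\circ\widehat F=F$ and $J_{\widehat F}>0$ a.e. Indeed, the orientation determines the hemisphere for each cell, and the two inverses of $\pi_d$ agree on the boundary of the cube.

Let $\lambda(t)={\rm dist}(t,2\mathbb Z)$, and note that $\lambda(2\lambda(t))=\lambda(2t)$. For $1\le i\le d$, let $\omega_i:\Sp^d\to\Sp^d$ be the lift of the map obtained from $\pi_d$ by replacing its $i$-th component $y_i$ with $\lambda(2y_i)$. For an integer $j\ge0$ and $c>0$, let $\Psi_{j,c}:\Sp^{d-1}\times\R\to\Sp^d$ be the lift of
\[
(\theta,h)\mapsto\big(\lambda(2^j\xi_1),\dots,\lambda(2^j\xi_{d-1}),\lambda(ch)\big),\qquad\xi=\pi_{d-1}(\theta).
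\]
By the uniqueness of lifts,
\begin{equation}\label{semiconj}
\omega_d\circ\Psi_{j,c}=\Psi_{j,2c},\qquad\omega_1\circ\dots\circ\omega_{d-1}\circ\Psi_{j,c}=\Psi_{j+1,c}.
\end{equation}
For the same reason, $\omega_i=O_i\,\omega_d\,O_i^{-1}$ for $i<d$, where $O_i\in SO(n)$ exchanges the $i$-th and $d$-th coordinates and changes the sign of the last one. Choose smooth paths $O_i(s)$, $0\le s\le1$, in $SO(n)$ from the identity to $O_i$. Put $\omega_i^s=O_i(s)\,\omega_d\,O_i(s)^{-1}$ and $c_j=2^{-(d-1)j}$, and define
\[
\Phi_{j+s}=\omega_1^s\circ\dots\circ\omega_{d-1}^s\circ\Psi_{j,c_{j+1}}\qquad\hbox{for $0\le s\le1$.}
\]
By \eqref{semiconj}, the right-hand side equals $\Psi_{j,c_j}$ at $s=0$ and $\Psi_{j+1,c_{j+1}}$ at $s=1$. Hence $\Phi$ is well defined.

The maps $\omega_i^s$ are Lipschitz, jointly in $s$ and the point, and their Jacobians are bounded below by a positive constant depending only on $n$. The derivatives of $\Psi_{j,c_{j+1}}$ in $\theta$ and $h$ are bounded by $C2^j$ and $Cc_j$. Its Jacobian is comparable to $2^{(d-1)j}c_{j+1}=2^{1-d}$. All factors are piecewise bi-Lipschitz, so the chain rule applies and gives the estimates.
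\end{proof}

This reduces the construction of examples to a computation in two variables. We use the coordinates $r=|x'|$, $\tau=\log(1/r)$ and $\theta=x'/r$. For functions of $(\tau,z)$, we write $[F,G]=F_\tau G_z-F_zG_\tau$.

\begin{lemma}\label{realize}
There is $\ep_0=\ep_0(n)>0$ with the following property. Let $\mathcal I$ be a bounded open interval, and let $T$, $H$ and $N\ge1$ be smooth functions on $(\tau_*,\infty)\times\mathcal I$. Assume that
\begin{gather}
|T_\tau|+r|T_z|+|N_\tau|+r|N_z|\le CN,\qquad|H_\tau|+r|H_z|\le CN^{n-1},\label{h1}\\
[T,H]>0,\qquad N^{n-3}|[T,N]|\le\ep_0[T,H],\qquad[N,H]\ne0\ \hbox{ a.e.},\label{h2}
\end{gather}
and that $Ne^{\tau-T}$ is bounded. Then there is a Lipschitz mapping $f$ of $\{|x'|<e^{-\tau_*}\}\times\mathcal I$ into $\rn$ which vanishes exactly on the axis and satisfies
\[
J_f>0,\qquad K_f\le\frac{CN^n}{r\,[T,H]}\qquad\hbox{a.e.}
\]
\end{lemma}

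\begin{proof}
Let $\nu=\log_2N$. Define $f=e^{-T}\Phi_\nu(\theta,H)$ off the axis, and $f=0$ on it. Since $[N,H]\ne0$ a.e., the map $x\mapsto(\nu,\theta,H)$ is a local diffeomorphism outside a closed null set. So the chain rule applies a.e.

The map $(t,y)\mapsto e^{-t}y$ is conformal on $\R\times\Sp^{n-1}$. It thus suffices to estimate the distortion of $F=(T,\Phi_\nu(\theta,H))$. Lemma \ref{family} and \eqref{h1} give $|DF|\le CN/r$. In particular, $|Df|\le CNe^{\tau-T}\le C$ and $|f|\le Cr$, so $f$ is Lipschitz.

Let $d\theta$ be the volume form of $\Sp^{n-2}$. The pull-back under $\Phi$ of the volume form of $\Sp^{n-1}$ is
\[
a\,d\theta\wedge dh+b\,d\theta\wedge d\nu+(\hbox{terms containing }dh\wedge d\nu),
\]
where $a\ge1/L$ and $|b|\le L^{n-1}2^{(n-2)\nu}$. Now $dT\wedge dH\wedge d\nu=0$, because these three functions depend on two variables only. The Euclidean volume element is $r^{n-1}d\tau\,dz\,d\theta$. Hence, up to a fixed sign,
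\[
J_F=r^{1-n}\Big(a[T,H]+\frac{b\,[T,N]}{N\log2}\Big)\ge\frac{r^{1-n}[T,H]}{2L},
\]
provided that $\ep_0=(\log2)/(2L^n)$. We compose $f$ with a reflection if its Jacobian is negative, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{weak}]
(i) Let $\mu(t)=|B\cap\{K>t\}|$. By \eqref{small},
\[
\int_{B\cap\{K>t\}}K^{n-1}dx=t^{n-1}\mu(t)+(n-1)\int_t^\infty s^{n-2}\mu(s)\,ds=o\big((\log t)^{2-n}(\log\log t)^{1-n}\big).
\]
Thus $K\in L^{n-1}(B)$ and $\Theta_B(s)=o(1/s)$. This implies \eqref{crit}.

(ii) For $2<z<3$ and large $\tau$, let
\[
T=\tau^z,\qquad N=\tau^{z-1},\qquad H=\tau N^{n-1}=T^{n-1}\tau^{2-n}.
\]
Each of these functions is a power of $\tau$ whose exponent is affine in $z$. Its $\tau$-derivative is therefore at most $C/\tau$ times the function, and its $z$-derivative at most $C\log\tau$ times the function. This gives \eqref{h1}. Also, $Ne^{\tau-T}$ is bounded, since $T\ge\tau^2$. From $T_z=N\tau\log\tau$ we compute
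\[
[T,H]=(n-2)N^n\tau\log\tau,\qquad[T,N]=N^2\log\tau,\qquad[N,H]=-N^n\log\tau .
\]
So \eqref{h2} holds for large $\tau$, and Lemma \ref{realize} yields \eqref{profile}.

If $K_f(x)>t$ and $t$ is large, then $r<C/t$, and hence $\tau\ge\frac12\log t$. Using \eqref{profile} again, we get $r\le C/(t\log t\log\log t)$. This proves the bound for $|\{K_f>t\}|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{orlicz}]
(i) Let $\varphi(t)=A(t)/t^{n-1}$. Denote by $\psi(s)$ the second function in \eqref{regular}, regarded as a function of $s=\log\log t\ge s_0$, with $s_0$ large. Condition \eqref{ours} says that $\int^\infty\psi\,ds=\infty$. If $\psi$ is non-decreasing, then $L^A_\loc$ is contained in the space that corresponds to $\psi=1$. We may thus assume that $\psi$ is non-increasing. Then $A(2t)\le CA(t)$ for large $t$, and so $A(K)\in L^1(B)$ for every ball $B\subset\subset\Omega$.

By the first condition in \eqref{regular}, $K\in L^{n-1}(B)$, and $e^{-\ep s}\varphi(\exp e^s)$ is non-decreasing. Fubini's theorem gives
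\begin{align}\label{finite}
\int_{s_0}^\infty(s\Theta_B)^{n-1}\psi\,ds&=\int_{B\cap\{K>\exp e^{s_0}\}}K^{n-1}\int_{s_0}^{\log\log K}\varphi(\exp e^s)\,ds\,dx\\
&\le\frac1\ep\int_BA(K)\,dx<\infty .\nonumber
\end{align}
On the other hand, write $\sqrt{\Theta_B}=(s\Theta_B)^{1/2}s^{-1/2}$. H\"older's inequality with exponent $2(n-1)>2$ shows that
\[
\frac1{\sqrt m}\int_0^m\sqrt{\Theta_B}\,ds\le C\bigg(\frac1m\int_0^m(s\Theta_B)^{n-1}ds\bigg)^{\frac1{2(n-1)}} .
\]
If \eqref{crit} failed, there would consequently be $\delta,C>0$ such that
\[
\int_{s_0}^m(s\Theta_B)^{n-1}ds\ge\delta(m-s_0)-C\qquad\hbox{for all $m\ge s_0$.}
\]
Apply this to the intervals $\{s\ge s_0:\psi(s)>\lambda\}$, and integrate over $\lambda\in(0,\psi(s_0))$. The left-hand side of \eqref{finite} is then at least $\delta\int_{s_0}^\infty\psi\,ds-C\psi(s_0)=\infty$, a contradiction. So Theorem \ref{criterion} applies.

(ii) Let $f$ be the mapping of Theorem \ref{weak}(ii). Since $A'(t)\le A(2t)/t$ and \eqref{ours} fails,
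\[
\int_UA(K_f/2)\,dx=\int_0^\infty A'(t)\,|\{K_f>2t\}|\,dt<\infty .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The assumptions are unchanged if $A(t)$ is replaced by $A(\lambda t)$, so we may suppose that $A(K)\in L^1(B)$. Let $\varphi_j$ be the value of $A(t)/t^{n-1}$ at $t=\exp e^j$. Let $\delta_j$ be the integral of $K^{n-1}$ over $B\cap\{\exp e^j<K\le\exp e^{j+1}\}$. By monotonicity and \eqref{calderon}, both $\sum\varphi_j\delta_j$ and $\sum e^j\varphi_j^{-1/(n-2)}$ converge, the sums being taken over large $j$. Subadditivity and H\"older's inequality give
\[
\int_0^\infty\Theta_B\,ds\le C\sum_{j\ge0}e^{j\frac{n-2}{n-1}}\delta_j^{\frac1{n-1}}<\infty .
\]
By the Cauchy-Schwarz inequality, the limit inferior in \eqref{crit} is at most $(\int_a^\infty\Theta_B\,ds)^{1/2}$ for every $a>0$. It therefore vanishes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lorentz}]
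Let $q\le\frac1{n-1}$, and suppose that the conclusion fails. Normalize $f$ as in Lemma \ref{reduction}. In $B_{r_1}$ we have $K^{1/n}\in L^{n(n-1),\,n/(n-1)}$, and $g\in L^n$ by \eqref{MVest}. H\"older's inequality for Lorentz spaces gives $K^{1/n}g\in L^{n-1,1}(B_{r_1})$. By \eqref{setting}, the function $\min\{\log u,M\}$ has oscillation at least $M-\log t_1$ on $S_\rho$ for all $\rho\in[r_0,r_1]$. Integrate \eqref{stein} in $\rho$ and use Jensen's inequality. This yields
\[
M-\log t_1\le C\int_0^\infty|B_{r_1}\cap\{K^{1/n}g>t\}|^{\frac1{n-1}}dt<\infty
\]
for every $M$, which is absurd.

For the converse, we may assume that $\frac1{n-1}<q\le1$. Choose $\gamma\in(0,1)$ with $q\gamma(n-1)>1$, and let $N_0=\max\{2,1/\ep_0\}$. We take a frequency with sparse peaks:
\[
N(\tau)=N_0+\sum_{j\ge1}\frac{2^{\gamma j}}{\cosh(\tau-2^j)} .
\]
This function is real analytic and nonconstant, and $|N'|\le N$. For $\tau\ge1$ we have $2^j\le\tau(1+|\tau-2^j|)$, and so
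\begin{equation}\label{peaks}
\frac{N(\tau)-N_0}\tau\le C\sum_{j\ge1}2^{(\gamma-1)j}e^{-|\tau-2^j|/2}\le C .
\end{equation}
For $\tau>2$ and $1<z<2$, set
\[
v(\tau)=\int_0^\tau N,\qquad w(\tau)=\int_0^\tau N^{n-1},\qquad T=(3-z)v,\qquad H=zw .
\]
Then $v\ge N_0\tau$. Integrating over $[2^j-1,2^j]$, where $2^j\le\tau<2^{j+1}$, we also get $w\ge c\,\tau^{\gamma(n-1)}$. The functions $N,v,w$ grow at most polynomially, so \eqref{h1} holds and $Ne^{\tau-T}$ is bounded. Moreover,
\[
[T,H]\ge Nw+vN^{n-1},\qquad[T,N]=vN',\qquad[N,H]=N'w ,
\]
which gives \eqref{h2}. Lemma \ref{realize} provides a nonconstant Lipschitz mapping, vanishing on a segment, with
\[
K_f\le Ce^\tau\min\Big\{\frac{N^{n-1}}w,\frac Nv\Big\}.
\]
Use the first entry of the minimum where $N\le2N_0$. Elsewhere, use the second entry and \eqref{peaks}. It follows that
\[
K_f\le Ce^\tau k(\tau),\qquad k(\tau)=\tau^{-\gamma(n-1)}+\sum_{j\ge1}2^{(\gamma-1)j}e^{-|\tau-2^j|/2}.
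\]
On the set $\{i\le\tau<i+1\}$, whose measure is at most $Ce^{-(n-1)i}$, we have $K_f\le Ce^ik(i)$. As $q\le1$, subadditivity gives
\[
\int_0^\infty t^{q-1}|\{K_f>t\}|^{\frac q{n-1}}dt\le C\sum_{i\ge2}k(i)^q\le C\sum_{i\ge2}i^{-q\gamma(n-1)}+C\sum_{j\ge1}2^{(\gamma-1)jq}<\infty .\qedhere
\]
\end{proof}

\section{Examples}\label{examples}

\subsection{The power-logarithmic scale}

\begin{example}\label{zygmund}
Let $A$ be a Young function such that, for large $t$,
\[
A(t)=t^{n-1}(\log t)^\alpha(\log\log t)^\beta(\log\log\log t)^\gamma .
\]
All nonconstant mappings of finite distortion in $W^{1,n}_\loc$ with $K_f\in L^A_\loc$ are discrete and open if and only if one of the following holds:
\[
\begin{cases}
\alpha>n-2,\\
\alpha=n-2\ \hbox{ and }\ \beta>n-2,\\
\alpha=\beta=n-2\ \hbox{ and }\ \gamma\ge-1 .
\end{cases}
\]
Indeed, these are exactly the cases in which \eqref{ours} holds, and in each of them $A$ is regular. The same statement is true in $W^{1,P}_\loc$ with, for instance, $P(t)=t^n/\log(e+t)$.

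When $\alpha=\beta=n-2$, condition \eqref{calderon} requires $\gamma>n-2$. It is therefore not necessary. In three dimensions, the distortion may lie in $L^2\log L\log\log L$, but $L^2\log L\,(\log\log L)^\beta$ is too large for every $\beta<1$.
\end{example}

\subsection{A Young function of irregular growth}

The monotonicity assumptions in Corollary \ref{cor} and Theorem \ref{orlicz}(i) resemble the one in \eqref{P}, which is dispensed with in \cite{CC}. Ours cannot simply be omitted.

\begin{proposition}\label{irregular}
There exist a Young function $A$, satisfying both \eqref{calderon} and \eqref{ours}, and a nonconstant Lipschitz mapping with $K_f\in L^A$ which is not discrete.
\end{proposition}

\begin{proof}
Let $f$ be the mapping from Theorem \ref{lorentz} with $q=1$. We pass from the Lorentz space to an Orlicz space as in \cite{KKM}. The function $\mu(t)=|\{K_f>t\}|$ is bounded, and it is positive by Reshetnyak's theorem. The function $a=\mu^{-\frac{n-2}{n-1}}$ is non-decreasing, so $A(t)=\int_0^ta$ is a Young function. We have
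\[
\int A(K_f)\,dx=\int_0^\infty a\mu\,dt=\int_0^\infty\mu^{\frac1{n-1}}dt=\int_0^\infty a^{-\frac1{n-2}}dt<\infty .
\]
Since $A(t)\ge\frac t2a(\frac t2)$, condition \eqref{calderon} follows. Finally, by H\"older's inequality,
\[
\int^\infty\frac{dt}{t\log t\log\log t}\le\bigg(\int^\infty\frac{A(t)\,dt}{t^n(\log t\log\log t)^{n-1}}\bigg)^{\frac1{n-1}}\bigg(\int^\infty\Big(\frac t{A(t)}\Big)^{\frac1{n-2}}dt\bigg)^{\frac{n-2}{n-1}} .
\]
The left-hand side is infinite, so \eqref{ours} holds as well.
\end{proof}

\begin{thebibliography}{KKMOZ}

\bibitem[Ba]{Ba} J.M.Ball, Global invertibility of Sobolev functions and the interpenetration of matter, \emph{Proc. Roy. Soc. Edinburgh Sect. A} \textbf{88} (1981), 315--328.

\bibitem[BS]{BS} P.Bella \& M.Sch\"affner, Local boundedness and Harnack inequality for solutions of linear nonuniformly elliptic equations, \emph{Comm. Pure Appl. Math.} \textbf{74} (2021), 453--477.

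\bibitem[Bj]{Bj} J.Bj\"orn, Mappings with dilatation in Orlicz spaces, \emph{Collect. Math.} \textbf{53} (2002), 303--311.

\bibitem[CC]{CC} M.Carozza \& A.Cianchi, Continuity properties of weakly monotone Orlicz-Sobolev functions, arXiv preprint, November 2017.

\bibitem[DP]{DP} D.Drasin \& P.Pankka, Sharpness of Rickman's Picard theorem in all dimensions, \emph{Acta Math.} \textbf{214} (2015), 209--306.

\bibitem[DS]{DS} S.Dutta \& A.Schl\"omerkemper, Existence of homeomorphic minimizers via mappings of finite distortion in compressible magnetoelasticity, arXiv:2608.13323.

\bibitem[GV]{GV} V.M.Gol'dstein \& S.K.Vodop'yanov, Quasiconformal mappings and spaces of functions with generalized first derivatives, \emph{Sibirsk. Mat. Z.} \textbf{17} (1976), 515--531.

\bibitem[HeK]{HeK} J.Heinonen \& P.Koskela, Sobolev mappings with integrable dilatations, \emph{Arch. Rational Mech. Anal.} \textbf{125} (1993), 81--97.

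\bibitem[HK]{HK} S.Hencl \& P.Koskela, Mappings of finite distortion: discreteness and openness for quasi-light mappings, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} \textbf{22} (2005), 331--342.

\bibitem[HM]{HM} S.Hencl \& J.Mal\'y, Mappings of finite distortion: Hausdorff measure of zero sets, \emph{Math. Ann.} \textbf{324} (2002), 451--464.

\bibitem[HR1]{HR1} S.Hencl \& K.Rajala, Optimal assumptions for discreteness, \emph{Arch. Rational Mech. Anal.} \textbf{207} (2013), 775--783.

\bibitem[HR2]{HR2} S.Hencl \& K.Rajala, Openness and discreteness for mappings of finite distortion, \emph{Rend. Lincei Mat. Appl.} \textbf{23} (2012), 429--435.

\bibitem[IKO]{IKO} T.Iwaniec, P.Koskela \& J.Onninen, Mappings of finite distortion: monotonicity and continuity, \emph{Invent. Math.} \textbf{144} (2001), 507--531.

\bibitem[IS]{IS} T.Iwaniec \& V.\v Sver\'ak, On mappings with integrable dilatation, \emph{Proc. Amer. Math. Soc.} \textbf{118} (1993), 181--188.

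\bibitem[KKM]{KKM} J.Kauhanen, P.Koskela \& J.Mal\'y, On functions with derivatives in a Lorentz space, \emph{Manuscripta Math.} \textbf{100} (1999), 87--101.

\bibitem[KKMOZ]{KKMOZ} J.Kauhanen, P.Koskela, J.Mal\'y, J.Onninen \& X.Zhong, Mappings of finite distortion: sharp Orlicz-conditions, \emph{Rev. Mat. Iberoamericana} \textbf{19} (2003), 857--872.

\bibitem[Man]{Man} J.J.Manfredi, Weakly monotone functions, \emph{J. Geom. Anal.} \textbf{4} (1994), 393--402.

\bibitem[MV]{MV} J.J.Manfredi \& E.Villamor, An extension of Reshetnyak's theorem, \emph{Indiana Univ. Math. J.} \textbf{47} (1998), 1131--1145.

\bibitem[OZ]{OZ} J.Onninen \& X.Zhong, Mappings of finite distortion: a new proof for discreteness and openness, \emph{Proc. Roy. Soc. Edinburgh Sect. A} \textbf{138} (2008), 1097--1102.

\bibitem[Ra]{Ra} K.Rajala, Remarks on the Iwaniec-\v Sver\'ak conjecture, \emph{Indiana Univ. Math. J.} \textbf{59} (2010), 2027--2039.

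\bibitem[Re]{Re} Yu.G.Reshetnyak, ``Space mappings with bounded distortion'', Transl. Math. Monographs 73, Amer. Math. Soc., Providence, 1989.

\bibitem[Ri]{Ri} S.Rickman, The analogue of Picard's theorem for quasiregular mappings in dimension three, \emph{Acta Math.} \textbf{154} (1985), 195--242.

\bibitem[St]{St} E.M.Stein, Editor's note: the differentiability of functions in $\rn$, \emph{Ann. of Math.} \textbf{113} (1981), 383--385.

\bibitem[TY]{TY} C.J.Titus \& G.S.Young, The extension of interiority, with some applications, \emph{Trans. Amer. Math. Soc.} \textbf{103} (1962), 329--340.

\bibitem[Tr]{Tr} N.S.Trudinger, On imbeddings into Orlicz spaces and some applications, \emph{J. Math. Mech.} \textbf{17} (1967), 473--483.

\bibitem[Zo]{Zo} V.A.Zorich, A theorem of M.A.Lavrent'ev on quasiconformal space maps, \emph{Mat. Sb.} \textbf{74} (1967), 417--433.

\end{thebibliography}
\end{document}
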